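\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\natls}{{\mathbb N}}
\newcommand{\reals}{{\mathbb R}}
\newcommand{\zed}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\Img}{\operatorname{Im}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\st}{\;:\;}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Cocycles of groups satisfying a law]
{Cocycles and measure equivalence for groups satisfying a law}
\author{Claude}
\date{Autonomous unpublished manuscript}

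\begin{document}

\begin{abstract}
Let $\Gamma$ be a countable group satisfying a nontrivial law. We show
that $\Gamma$ is not measure equivalent to any non-amenable linear
group, nor to any acylindrically hyperbolic group. We also show that
every measurable matrix cocycle over an ergodic probability measure
preserving action of $\Gamma$ becomes triangular on a measure
preserving extension. No integrability is assumed.

These statements are measurable versions of Platonov's theorem on
linear groups with a law. The proof is a finite ping-pong argument in
an ultrapower of the action.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Statement of the main results}

A group $\Gamma$ \emph{satisfies a law} if there is a nontrivial
reduced word $w$ such that $w(a_1,\dots,a_m)=1$ for all
$a_1,\dots,a_m\in\Gamma$. Such a group has no non-abelian free
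subgroup, but it need not be amenable: by Adian \cite{Adian}, the free
Burnside group $B(m,n)$ is non-amenable for $m\ge2$ and odd $n\ge665$.
No such example is linear, because a linear group with a law is
virtually solvable (Platonov \cite{Platonov}; see also Tits
\cite{Tits}). We ask whether this remains so up to measure equivalence.

\begin{definition}\label{def:ME}
A \emph{coupling} of countable groups $\Gamma$ and $\Lambda$ is a
nonzero standard measure space with commuting free measure preserving
actions of $\Gamma$ and $\Lambda$, each having a fundamental domain.
We say that $\Gamma$ \emph{measure embeds} in $\Lambda$ if there is a
coupling in which the domain of $\Lambda$ has finite measure. The groups
are \emph{measure equivalent} if both domains can be taken of finite
measure.
\end{definition}

\begin{definition}
An isometric action on a geodesic Gromov hyperbolic space (not
necessarily proper) is of \emph{general type} if it has two loxodromic
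elements with no common fixed point on the boundary.
\end{definition}

Our main result is the following:

\begin{theorem}\label{theorem:ME}
Let $\Gamma$ and $\Lambda$ be countable groups, and suppose that
$\Gamma$ satisfies a law. Assume either that $\Lambda$ is measure
equivalent to $\Gamma$, or that $\Lambda$ has a free ergodic probability
measure preserving action with the same orbits as some (possibly
non-free) action of $\Gamma$. Then,
\begin{itemize}
\item[{\rm (a)}] every finite-dimensional linear representation of
$\Lambda$, over any field, has amenable image;
\item[{\rm (b)}] $\Lambda$ has no action of general type on a
hyperbolic space.
\end{itemize}
\end{theorem}

In particular, a non-amenable group with a law is not measure
equivalent to any linear group. By (b), no group with a law is measure
equivalent to a non-elementary hyperbolic group, to any other
acylindrically hyperbolic group \cite{Osin}, or to a group having one of
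these as a quotient.

How far measure equivalence detects free subgroups is an old question
(see \cite{Gaboriau:examples}, \cite{Shalom} for background). Gaboriau
and Lyons \cite{Gaboriau:Lyons} proved that the free group $F_2$ measure
embeds in every non-amenable group, with or without a law. In the other
direction, Feldkamp and Kionke \cite{Feldkamp:Kionke} showed that
$B(m,p)$ has vanishing first $\ell^2$-Betti number for large primes $p$.
Donoso-Echenique and Silva \cite{DES} recently proved that free Burnside
groups of large odd exponent have cost one and have no free treeable
action. So these groups are not measure equivalent to $F_2$.

Numerical invariants of this kind cannot give
Theorem~\ref{theorem:ME}. For instance, $B(m,n)\wr\zed$ and the
fundamental group of a closed fibered hyperbolic $3$-manifold both have
cost one, and all their $\ell^2$-Betti numbers vanish. For a few rigid
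groups $\Lambda$, such as higher rank lattices \cite{Furman} and mapping
class groups \cite{Kida}, the absence of a measure equivalence follows
from a description of the whole equivalence class. A counterpart of (b)
for quasi-isometries is the theorem of Dru\c tu and Sapir
\cite{Drutu:Sapir} on cut points in asymptotic cones of groups with a
law.

We do not decide whether a group with a law can be measure equivalent to
\emph{some} group containing $F_2$. Also, the proof uses one fixed word,
and it says nothing about groups which merely have no free subgroups.

\subsection*{Standing assumptions}
Throughout the paper,
\begin{itemize}
\item[(A1)] $\Gamma$ is a countable group acting on a standard Borel
space $X$;
\item[(A2)] $\nu$ is an ergodic $\Gamma$-invariant probability measure
on $X$;
\item[(A3)] $\alpha$ is a Borel cocycle on $\Gamma\times X$, that is,
$\alpha(\gamma\gamma',x)=\alpha(\gamma,\gamma'x)\alpha(\gamma',x)$.
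\end{itemize}
The action need not be free, and no moment condition is placed on
$\alpha$.

\subsection{Linear cocycles}

The same method gives Platonov's theorem for cocycles. By an
\emph{extension} of $X$ we mean an ergodic probability measure
preserving $\Gamma$-space $Y$ with an equivariant measure preserving map
$Y\to X$. We keep the name $\alpha$ for the lift of $\alpha$ to $Y$.

\begin{theorem}\label{theorem:triangular}
Let $k$ be a local field and let $\alpha:\Gamma\times X\to GL_d(k)$ be a
cocycle. If $\Gamma$ satisfies a law, then there are an extension $Y$
and a measurable map $C:Y\to GL_d(k)$ such that
$C(\gamma y)^{-1}\alpha(\gamma,y)C(y)$ is upper triangular for all
$\gamma\in\Gamma$ and almost all $y\in Y$.
\end{theorem}

\begin{corollary}\label{cor:linear}
Let $\Gamma$, $k$ and $\alpha$ be as in Theorem~\ref{theorem:triangular}.
\begin{itemize}
\item[{\rm (a)}] If $k=\reals$, then $\alpha$ is cohomologous over $X$
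to a cocycle with values in a closed amenable subgroup.
\item[{\rm (b)}] Let $\mu$ be a symmetric generating probability measure
on $\Gamma$ for which $\log^+\|\alpha^{\pm1}\|$ is
$\mu\times\nu$-integrable. Then all Lyapunov exponents of $\alpha$ along
the $\mu$-random walk vanish.
\item[{\rm (c)}] If $\Gamma$ measure embeds in a discrete subgroup of
$GL_d(k)$, then $\Gamma$ is amenable.
\end{itemize}
\end{corollary}

Part (b) applies, for example, to the derivative cocycle of a group of
diffeomorphisms which satisfies a law and preserves a probability
measure.

\begin{remark}
It is essential that $\nu$ be finite. If $\Gamma$ is non-amenable, then
\cite{Gaboriau:Lyons} gives a coupling $\Omega$ of $\Gamma$ with
$F_2\subset SL_2(\zed)$ such that $\Omega/\Gamma$ has finite measure.
The resulting cocycle over $\Omega/F_2$ preserves no measurable family
of probability measures on the projective line, since averaging such a
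family over $\Omega/\Gamma$ would give an $F_2$-invariant measure.
\end{remark}

\subsection{Cofinite cocycles}

The two hypotheses of Theorem~\ref{theorem:ME} have a common
generalization. If $\alpha$ takes values in a countable group $\Lambda$,
then $\Gamma$ acts on $X\times\Lambda$ by
$\gamma(x,\lambda)=(\gamma x,\alpha(\gamma,x)\lambda)$. This action
commutes with right multiplication by $\Lambda$.

\begin{definition}
We call $\alpha:\Gamma\times X\to\Lambda$ \emph{cofinite} if the
$\sigma$-algebra of $\Gamma$-invariant measurable subsets of
$X\times\Lambda$ carries a $\Lambda$-invariant probability measure
$\tau$ which vanishes on null sets.
\end{definition}

\begin{theorem}\label{theorem:cofinite}
If $\Gamma$ satisfies a law and $\alpha:\Gamma\times X\to\Lambda$ is
cofinite, then $\Lambda$ has properties {\rm (a)} and {\rm (b)} of
Theorem~\ref{theorem:ME}.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{theorem:ME} assuming
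Theorem~\ref{theorem:cofinite}]
In the first case, choose a coupling $(\Omega,m)$ with both domains of
finite measure which is ergodic for $\Gamma\times\Lambda$
\cite[Lemma~2.2]{Furman}. Then $\Gamma$ acts ergodically on
$X=\Omega/\Lambda$, and a fundamental domain for $\Lambda$ identifies
$\Omega$ with $X\times\Lambda$ and defines a cocycle. If $D$ is a
fundamental domain for $\Gamma$, put $\tau(E)=m(E\cap D)/m(D)$. This
does not depend on $D$, so it is $\Lambda$-invariant.

In the second case, define $\alpha$ by $\alpha(\gamma,x)x=\gamma x$. The
fibers of the map $(x,\lambda)\mapsto\lambda^{-1}x$ are the
$\Gamma$-orbits in $X\times\Lambda$, and we take for $\tau$ the pullback
of $\nu$.
\end{proof}

Theorems~\ref{theorem:triangular} and \ref{theorem:cofinite} both come
from one criterion for the absence of laws,
Theorem~\ref{theorem:criterion}. When $\alpha(w(a_1,\dots,a_m),x)$ is
expanded by the cocycle relation, each letter is evaluated at several
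points, and the later points depend on the letters. However, once the
letters are fixed, each of these points has distribution $\nu$. It is
therefore enough to arrange each ping-pong condition outside a set of
small measure, since the number of conditions is bounded in terms of the
length of $w$.

The tools come from the theory of random matrix products. The zero-one
law in \S\ref{sec:transverse} is a version of Furstenberg's maximum
principle \cite{Furstenberg}, which appears in this role in
\cite{Guivarch:Raugi}, \cite{Goldsheid:Margulis} and, for cocycles, in
\cite[Lemma~4.1]{Eskin:Matheus}. Limit matrices of minimal rank are used
as in \cite{Goldsheid:Margulis} and \cite{AMS}. Boundedness of cocycles
is understood in the sense of Schmidt \cite{Schmidt}.

\section{Limits of matrices and of isometries}\label{sec:limits}

The cocycle plays no part in this section. Fix a non-principal
ultrafilter $\omega$ on $\natls$. For a set $A$, write
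$A^*=A^\natls/\omega$ for its ultrapower and $[a_n]$ for the class of a
sequence. We identify $A$ with the constant sequences.

We consider two kinds of groups $H$, each with a symmetric subadditive
function $|\cdot|:H\to[0,\infty)$. In both cases, let
\[
H_b=\{[a_n]\in H^*\st\lim\nolimits_\omega|a_n|<\infty\}.
\]
We will define a set $Z$ on which $H_b$ acts, a family of subsets of $Z$
called \emph{flats}, and two flats $\Img a$ and $\Ker a$ for each
$a\in H^*$.

\subsection{The linear case}
Let $k$ be a field with an absolute value, separable as a metric space.
Let $d\ge2$, $H=GL_d(k)$ and $|h|=\log\|h\|+\log\|h^{-1}\|$, where
$\|h\|$ is the largest sum of absolute values along a row. The bounded
sequences in $k$, modulo those with $\lim_\omega|x_n|=0$, form a valued
field $k_\omega\supset k$. If $k$ is a local field, then $k_\omega=k$.

Let $Z$ be the projective space of $k_\omega^d$. A flat of dimension $j$
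is the projectivization of a linear subspace of dimension $j$, and we do
not distinguish between the two. For $a=[a_n]\in H^*$, divide $a_n$ by
its first entry of largest absolute value. The class of the resulting
sequence is a nonzero matrix $\bar a$ over $k_\omega$. We let $\Img a$
and $\Ker a$ be its image and kernel. Note that $\bar a$ is invertible
if and only if $a\in H_b$, and that
\begin{equation}\label{eq:product}
\text{if $\bar b\,\bar a\ne0$, then $\overline{ba}$ is a scalar multiple
of $\bar b\,\bar a$.}
\end{equation}
In particular, $H_b$ acts on $Z$.

\subsection{The hyperbolic case}
Let $H$ be a countable group with an action of general type on a
$\delta$-hyperbolic space $S$. Fix $o\in S$, put
$|h|=\operatorname{dist}(o,ho)$, and let $(\cdot|\cdot)$ be the Gromov
product at $o$. We will use the identity
\begin{equation}\label{eq:gromov}
(hp\,|\,ho)=|h|-(p\,|\,h^{-1}o),\qquad h\in H,\ p\in S.
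\end{equation}

Let $Z$ be the set of sequences $(p_n)$ in $S$ with
$\lim_\omega\operatorname{dist}(o,p_n)=\infty$, where $(p_n)$ and
$(p'_n)$ are identified if $\lim_\omega(p_n|p'_n)=\infty$. This is an
equivalence relation by hyperbolicity, and $H_b$ acts on $Z$. The flats
are $\emptyset$, the points, and $Z$, with dimensions $0$, $1$ and $2$
respectively. In this case we put $d=2$. For $a=[a_n]\notin H_b$, let
$\Img a$ and $\Ker a$ be the points defined by $(a_no)$ and
$(a_n^{-1}o)$. For $a\in H_b$, let $\Img a=Z$ and $\Ker a=\emptyset$.

\subsection{Common properties}
In both cases, an intersection of flats is a flat, a flat strictly
contained in another has smaller dimension, and $\dim Z=d$.

\begin{lemma}\label{lemma:axioms}
Let $a,b\in H^*$.
\begin{itemize}
\item[{\rm (a)}] We have $\Img a\ne\emptyset$ and $\Ker a\ne Z$.
Moreover, $\Img a=Z$ if and only if $a\in H_b$.
\item[{\rm (b)}] If $b\in H_b$, then $\Img(ba)=b\Img a$.
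\item[{\rm (c)}] If $\Img a\not\subset\Ker b$, then
$\Img(ba)\subset\Img b$ and $\dim\Img(ba)\le\dim\Img a$.
\end{itemize}
\end{lemma}

\begin{proof}
In the linear case everything follows from \eqref{eq:product}. In the
hyperbolic case (a) and (b) are immediate, and they give (c) for
$b\in H_b$. Let $b\notin H_b$. The hypothesis of (c) implies
$\lim_\omega(a_no\,|\,b_n^{-1}o)<\infty$, whether or not $a\in H_b$. By
\eqref{eq:gromov}, $\lim_\omega(b_na_no\,|\,b_no)=\infty$. So $\Img(ba)$
is the point $\Img b$.
\end{proof}

\subsection{Contracting elements}\label{sec:contracting}
In the linear case, call $g\in H$ \emph{contracting} if
$\theta^{-m}g^m$ converges, as $m\to\infty$, to a projection
$u\mapsto\ell(u)v$ of rank one, where $\theta\in k$, $v\in k^d$ and
$\ell\in(k^d)^*$. For a flat $Q$ of dimension $0<j<d$, with Pl\"ucker
vector $q\in\bigwedge^jk_\omega^d$, put
\[
f_+^g(Q)=\|v\wedge q\|/\|q\|,\qquad f_-^g(Q)=\|\iota_\ell q\|/\|q\|.
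\]
Here $\iota_\ell$ is contraction with $\ell$, and the norms are the
maxima of the coordinates. Thus $f_+^g(Q)=0$ means that $v\in Q$, and
$f_-^g(Q)=0$ means that $Q\subset\ker\ell$.

In the hyperbolic case, call $g$ \emph{contracting} if it is loxodromic.
Let $g^\pm\in Z$ be defined by $(g^{\pm n}o)$. For small $\kappa>0$, the
usual chain construction \cite[Chapter~7]{Ghys:Harpe} gives a metric
$\rho$ on $S$ which is comparable to $e^{-\kappa(p|p')}$ for $p\ne p'$.
Its ultralimit is a metric on $Z$, again denoted by $\rho$. For a point
$Q\in Z$, put $f_\pm^g(Q)=\rho(Q,g^\pm)$.

\begin{lemma}\label{lemma:north:south}
Let $g$ be contracting and $\eta>0$. Then $f_+^g(g^mQ)\to0$ as
$m\to\infty$, uniformly over the flats $Q$ with $f_-^g(Q)\ge\eta$.
\end{lemma}

\begin{proof}
In the linear case, take $\|q\|=1$. Contracting $q$ with $j-1$ suitable
coordinate forms gives $u\in Q$ with $\|u\|\le1$ and $|\ell(u)|\ge\eta$.
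The vectors $u_m=\theta^{-m}g^mu/\ell(u)$ lie in $g^mQ$ and tend to $v$
uniformly, and $f_+^g(g^mQ)\le d\,\|v-u_m\|$.

In the hyperbolic case, let $(p_n)$ represent $Q$. Then
$\lim_\omega(p_n|g^{-n}o)\le K$, with $K$ depending only on $\eta$. Since
$(g^{-m}o|g^{-n}o)\to\infty$ as $m,n\to\infty$, hyperbolicity gives
$\lim_\omega(p_n|g^{-m}o)\le K+\delta$ for $m\ge m_0(\eta)$. By
\eqref{eq:gromov}, $\lim_\omega(g^mp_n|g^mo)\ge|g^m|-K-\delta$. The
claim follows because $(g^mo|g^no)\to\infty$.
\end{proof}

\section{Cocycles over the ultrapower}\label{sec:ultra}

Let $H$ be as in \S\ref{sec:limits}, and let
$\alpha:\Gamma\times X\to H$ satisfy (A1)--(A3).

\subsection{The Loeb space}
We recall some standard facts (see \cite{Loeb}, \cite{CKT}). The set
$X^*$ carries a complete probability measure $\nu^*$, which gives the
ultraproduct of Borel sets $E_n\subset X$ the mass
$\lim_\omega\nu(E_n)$. If $f_n$ are Borel functions on $X$, then
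$[y_n]\mapsto\lim_\omega f_n(y_n)$ is measurable. If the $f_n$ are
uniformly bounded, then its integral is $\lim_\omega\int f_n\,d\nu$, and
every bounded measurable function on $X^*$ arises in this way, up to a
null set.

The group $\Gamma^*$ acts on $X^*$ preserving $\nu^*$, and it satisfies
the same laws as $\Gamma$. The formula
\[
\alpha^*([g_n],[y_n])=[\alpha(g_n,y_n)]
\]
defines a cocycle $\alpha^*:\Gamma^*\times X^*\to H^*$. For
$\gamma\in\Gamma$, we have $\alpha^*(\gamma,y)\in H_b$ almost everywhere.

Give $X$ a compact metrizable topology with the given Borel sets. The map
$\pi([y_n])=\lim_\omega y_n$ sends $\nu^*$ to $\nu$. By Lusin's theorem,
every Borel map $f$ from $X$ to a separable metric space satisfies
\begin{equation}\label{eq:lusin}
\lim\nolimits_\omega f(y_n)=f(\pi y)\quad\text{for almost all $y=[y_n]$.}
\end{equation}
In particular, $\pi$ is $\Gamma$-equivariant almost everywhere.

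Fix a symmetric probability measure $\mu$ on $\Gamma$ with full support,
and put
\[
\mu_N=\frac1N\sum_{n=1}^N\mu^{*n},\qquad \sigma_N=\mu_N*\mu_N .
\]
These measures are symmetric, and $\|\sigma_N*\mu-\sigma_N\|_1\le2/N$.
Let $P$ be the orthogonal projection of $L^2(X^*)$ onto the
$\Gamma$-invariant functions. By the mean ergodic theorem, averaging over
$\sigma_N$ converges strongly to $P$.

The action of $\Gamma$ on $X^*$ need not be ergodic. The following
substitute will suffice: for bounded real functions $f,f'$ on $X^*$,
there is $t\in\Gamma^*$ with
\begin{equation}\label{eq:ergodic}
\int f\cdot(f'\circ t^{-1})\,d\nu^*\le\int f\,d\nu^*\int f'\,d\nu^*.
\end{equation}
Indeed, represent $f$ and $f'$ by sequences $f_n$ and $f'_n$. The mean
ergodic theorem on $X$ gives $t_n\in\Gamma$ for which the corresponding
inequality holds with error $1/n$, and we take $t=[t_n]$.

\subsection{Fields of flats}
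A map $Q$ from $X^*$ to the set of flats is a \emph{field} if, up to a
null set, $X^*$ is a countable union of measurable pieces on each of
which $Q\equiv\emptyset$, or $Q\equiv Z$, or $Q([y_n])$ is given by Borel
maps $q_n$ on $X$ as follows.
\begin{itemize}
\item In the linear case, $q_n$ has values in $\bigwedge^jk^d$, and
$(q_n(y_n))$ represents a Pl\"ucker vector of $Q([y_n])$.
\item In the hyperbolic case, $q_n$ has values in the orbit $Ho$, and
$(q_n(y_n))$ represents the point $Q([y_n])$.
\end{itemize}
For $g\in\Gamma^*$, the maps
\[
I_g(y)=\Img\alpha^*(g,g^{-1}y),\qquad K_g(y)=\Ker\alpha^*(g,y)
\]
are fields. If $Q,Q'$ are fields and $s\in\Gamma$, then so are
$Q\cap Q'$ and
\[
Q_s(y)=\alpha^*(s,y)^{-1}Q(sy),
\]
and the sets $\{Q\subset Q'\}$ and $\{\dim Q=j\}$ are measurable. In the
linear case, these statements follow from Cramer's rule: ranks and
Pl\"ucker vectors are given by minors, and the absolute value of a minor
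is an ultralimit of Borel functions. In the hyperbolic case, they follow
from the same remark about Gromov products.

\begin{definition}\label{def:system}
An \emph{invariant system of flats} for $\alpha$ consists of an integer
$0<j<d$ and finite sets $\cS(y)=\{Q^1(y),\dots,Q^{n(y)}(y)\}$ of flats of
dimension $j$, where the $Q^i$ are fields and $n(y)\ge0$ is measurable
and not almost everywhere zero, such that
\[
\cS(\gamma y)=\alpha^*(\gamma,y)\cS(y)
\quad\text{for all $\gamma\in\Gamma$ and almost all $y\in X^*$.}
\]
We write $\beta_y$ for the uniform probability measure on $\cS(y)$, and
put $\beta_y=0$ if $\cS(y)$ is empty.
\end{definition}

\begin{definition}[cf. \cite{Schmidt}]
The cocycle $\alpha$ is \emph{bounded} if for each $\epsilon>0$ there is
$R$ such that $\nu\{x\st|\alpha(\gamma,x)|>R\}<\epsilon$ for all
$\gamma\in\Gamma$.
\end{definition}

Theorems~\ref{theorem:triangular} and \ref{theorem:cofinite} will be
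derived from the following criterion:

\begin{theorem}\label{theorem:criterion}
If $\alpha$ is not bounded and has no invariant system of flats, then
$\Gamma$ satisfies no law.
\end{theorem}

Given fields $U$ and $W$, we say that $\gamma\in\Gamma$ is
\emph{$\epsilon$-transverse} for $(U,W)$ if
\[
\nu^*\{y\st\alpha^*(\gamma,y)U(y)\subset W(\gamma y)\}\le\epsilon.
\]
The proof of Theorem~\ref{theorem:criterion} rests on the abundance of
such elements.

\begin{proposition}\label{prop:transverse}
Suppose that $\alpha$ has no invariant system of flats. Let $U,W$ be
fields with $U\ne\emptyset$ and $W\ne Z$ almost everywhere, and let
$\epsilon>0$. Then the $\sigma_N$-measure of the set of elements which
are $\epsilon$-transverse for $(U,W)$ tends to $1$ as $N\to\infty$.
\end{proposition}

\section{Proof of Proposition~\ref{prop:transverse}}
\label{sec:transverse}

\subsection{Stationary masses}
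By the cocycle relation, every field $Q$ satisfies
\begin{equation}\label{eq:shift}
Q_s(\gamma y)=\alpha^*(\gamma,y)Q_{s\gamma}(y).
\end{equation}
For a nonempty finite set $F\subset\Gamma$, put
$W_F=\bigcap_{t\in F}W_t$ and
\[
m_F^N(y)=\sum_{s\in\Gamma}\sigma_N(s)\,\one[\,U_s(y)\subset W_F(y)\,].
\]
The substitution $y\mapsto\gamma^{-1}y$ shows that the measure in the
definition of transversality equals
$\nu^*\{U_{\gamma^{-1}}\subset W\}$. Since $\sigma_N$ is symmetric, it is
enough, by Markov's inequality, to prove that
$\int m^N_{\{1\}}\,d\nu^*\to0$.

Suppose not. Pass to a subsequence along which these integrals stay
bounded away from zero and, for each $F$, the functions $m_F^N$ converge
weakly in $L^2(X^*)$ to a function $m_F$. Let $\cQ(y)$ be the countable
family of flats $W_F(y)$. It is closed under finite intersections, and
$\cQ(\gamma y)=\alpha^*(\gamma,y)\cQ(y)$ by \eqref{eq:shift}.

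On the measurable set $\{W_F=W_{F'}\}$ we have $m_F^N=m_{F'}^N$, hence
$m_F=m_{F'}$ almost everywhere. So, for almost all $y$, we may define the
\emph{mass} of a flat $Q=W_F(y)$ by $m_y(Q)=m_F(y)$. Linear inequalities
valid on a measurable set pass to weak limits. Therefore, for almost all
$y$, the empty flat has mass zero, and for all
$Q,Q_1,\dots,Q_p\in\cQ(y)$,
\begin{gather}
\sum_im_y(Q_i)\le1+\sum_{i<i'}m_y(Q_i\cap Q_{i'}),\label{eq:bonferroni}\\
m_y(Q)=\sum_{\gamma\in\Gamma}\mu(\gamma)\,
m_{\gamma y}(\alpha^*(\gamma,y)Q).\label{eq:stationary}
\end{gather}
Here \eqref{eq:bonferroni} comes from the inequality $c\le1+\binom c2$,
applied to the number $c$ of indices $i$ with $U_s(y)\subset Q_i$. For
\eqref{eq:stationary}, note that by \eqref{eq:shift},
\[
\sum_\gamma\mu(\gamma)\,m^N_{F\gamma^{-1}}(\gamma y)
=\sum_s(\sigma_N*\mu)(s)\,\one[\,U_s(y)\subset W_F(y)\,],
\]
and the right-hand side is within $2/N$ of $m_F^N(y)$.

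\subsection{A zero-one law}
Let $j$ be the least integer such that, for a positive measure set of
$y$, some flat of dimension $j$ in $\cQ(y)$ has positive mass. It exists
because $\int m_{\{1\}}\,d\nu^*>0$, and $0<j<d$.

Two distinct flats of dimension $j$ meet in a flat of smaller dimension,
which has mass zero. By \eqref{eq:bonferroni}, the masses of the flats of
dimension $j$ in $\cQ(y)$ have sum at most $1$. Let $f(y)$ be the
supremum of these masses (zero if there are no such flats). If $f(y)>0$,
then it is attained on a nonempty finite set $\cS(y)$ of flats. Otherwise
put $\cS(y)=\emptyset$.

By \eqref{eq:stationary}, $f\le\sum_\gamma\mu(\gamma)f\circ\gamma$. The
two sides have the same integral, so they are equal, and strict convexity
of $L^2$ gives $f\circ\gamma=f$ for all $\gamma$. Now let $Q\in\cS(y)$.
Every term $m_{\gamma y}(\alpha^*(\gamma,y)Q)$ in \eqref{eq:stationary}
is at most $f(y)$, and their average is $f(y)$. As $\mu$ has full
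support, $\alpha^*(\gamma,y)Q\in\cS(\gamma y)$ for all $\gamma$. Using
this for $\gamma^{-1}$ as well, we get
$\cS(\gamma y)=\alpha^*(\gamma,y)\cS(y)$.

The members of $\cS(y)$ are selected measurably among the countably many
fields $W_F$. So $\cS$ is an invariant system of flats, contrary to the
hypothesis. \qed

\section{Proof of Theorem~\ref{theorem:criterion}}\label{sec:criterion}

By Lemma~\ref{lemma:axioms}(a), Proposition~\ref{prop:transverse} applies
to all the pairs $(I_g,K_h)$ with $g,h\in\Gamma^*$.

\subsection{Images of minimal dimension}
Let $r$ be the least integer such that, for some $g\in\Gamma^*$, the set
\[
E_g=\{y\in X^*\st\dim I_g(y)=r\}
\]
has positive measure. Thus $\dim I_g\ge r$ almost everywhere, for every
$g\in\Gamma^*$.

Since $\alpha$ is not bounded, there are $\epsilon_0>0$ and
$g_n\in\Gamma$ with $\nu\{x\st|\alpha(g_n,x)|>n\}\ge\epsilon_0$. For
$g=[g_n]$, we have $\alpha^*(g,y)\notin H_b$ on a set of measure at least
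$\epsilon_0$. Hence $r<d$.

\begin{lemma}\label{lemma:compose}
Let $g,h\in\Gamma^*$, and let $\gamma\in\Gamma$ be $\epsilon$-transverse
for $(I_g,K_h)$. Then, outside a set of measure at most $\epsilon$, we
have $I_{h\gamma g}\subset I_h$, and every point of $E_h\cup h\gamma E_g$
belongs to $E_{h\gamma g}$.
\end{lemma}

\begin{proof}
Write $z=h\gamma y$, and put
\[
a=\alpha^*(\gamma,y)\,\alpha^*(g,g^{-1}y),\qquad b=\alpha^*(h,\gamma y).
\]
Then $\Img(ba)=I_{h\gamma g}(z)$, $\Img b=I_h(z)$ and
$\Ker b=K_h(\gamma y)$. By Lemma~\ref{lemma:axioms}(b),
$\Img a=\alpha^*(\gamma,y)I_g(y)$. Since $h\gamma$ preserves $\nu^*$, we
have $\Img a\not\subset\Ker b$ for $z$ outside a set of measure at most
$\epsilon$. For these $z$, Lemma~\ref{lemma:axioms}(c) gives
\[
I_{h\gamma g}(z)\subset I_h(z),\qquad
\dim I_{h\gamma g}(z)\le\dim I_g(y).
\]
The last assertion follows from the minimality of $r$.
\end{proof}

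\begin{lemma}\label{lemma:minimal}
For every $\epsilon>0$ there is $h\in\Gamma^*$ such that $E_h$ and
$E_{h^{-1}}$ both have measure at least $1-\epsilon$.
\end{lemma}

\begin{proof}
Let $p=\sup_{g\in\Gamma^*}\nu^*(E_g)>0$. We first show that $p=1$. Fix
$\eta>0$ and choose $g$ with $\nu^*(E_g)\ge p-\eta$. Put $A=g^{-1}E_g$
and $B=E_g$. By \eqref{eq:ergodic}, there is $t\in\Gamma^*$ with
\begin{equation}\label{eq:choice:t}
\int P\one_A\cdot\bigl((P\one_B)\circ t^{-1}\bigr)\,d\nu^*\le p^2.
\end{equation}
The $\sigma_N$-average over $\gamma$ of
$\int_{t\gamma B}P\one_A\,d\nu^*$ tends to the left-hand side of
\eqref{eq:choice:t}. So, by Proposition~\ref{prop:transverse}, there is
$\gamma\in\Gamma$ which is $\eta$-transverse for $(I_g,K_t)$ and
satisfies
\[
\int_{t\gamma B}P\one_A\,d\nu^*\le p^2+\eta.
\]
In turn, this integral is the limit of the $\sigma_N$-averages over
$\gamma'$ of $\nu^*(A\cap\gamma't\gamma B)$. So there is
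$\gamma'\in\Gamma$ which is $\eta$-transverse for $(I_{t\gamma g},K_g)$
and satisfies
\[
\nu^*(E_g\cap g\gamma't\gamma E_g)=\nu^*(A\cap\gamma't\gamma B)
\le p^2+2\eta.
\]
Apply Lemma~\ref{lemma:compose} twice. The set $E_{g\gamma't\gamma g}$
contains $E_g\cup g\gamma't\gamma E_g$, except for a set of measure at
most $2\eta$. Hence
\[
p\ge2(p-\eta)-(p^2+2\eta)-2\eta .
\]
Letting $\eta\to0$, we get $p^2\ge p$, so $p=1$.

Now take $g$ with $\nu^*(E_g)\ge1-\epsilon/2$. Since $\sigma_N$ is
symmetric, there is $\gamma\in\Gamma$ such that $\gamma$ and
$\gamma^{-1}$ are both $\epsilon/2$-transverse for $(I_g,K_{g^{-1}})$. By
Lemma~\ref{lemma:compose}, the elements $h=g^{-1}\gamma g$ and
$h^{-1}=g^{-1}\gamma^{-1}g$ have the required property.
\end{proof}

\subsection{Evaluating a word}
Let
\[
w=x_{i_L}^{e_L}\cdots x_{i_1}^{e_1},\qquad
L\ge1,\quad i_l\in\{1,\dots,m\},\quad e_l=\pm1,
\]
be a reduced word. Put $\epsilon=1/(2L)$ and take $h$ from
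Lemma~\ref{lemma:minimal}.

Choose $s_{\pm1},\dots,s_{\pm m}\in\Gamma$ independently with law
$\mu_N$. For $i\ne i'$, the element $s_is_{i'}^{-1}$ has law $\sigma_N$.
By Proposition~\ref{prop:transverse}, if $N$ is large, then we can fix a
choice for which all these elements are $\epsilon$-transverse for each of
the four pairs $(I_{h^{e}},K_{h^{e'}})$, $e,e'=\pm1$. Define
\[
a_i=s_i^{-1}h\,s_{-i}\in\Gamma^*,\qquad1\le i\le m.
\]
Then $a_i^e=s_{ei}^{-1}h^es_{-ei}$ for $e=\pm1$. Consequently,
\begin{equation}\label{eq:word}
w(a_1,\dots,a_m)=s_{e_Li_L}^{-1}\;g_L\;s_{-e_1i_1},
\end{equation}
where
\[
g_1=h^{e_1},\qquad g_{l+1}=h^{e_{l+1}}\gamma_l\,g_l,\qquad
\gamma_l=s_{-e_{l+1}i_{l+1}}\,s_{e_li_l}^{-1}.
\]
Since $w$ is reduced, the two indices in $\gamma_l$ are different. So
$\gamma_l$ is $\epsilon$-transverse for
$(I_{h^{e_l}},K_{h^{e_{l+1}}})$.

We claim that
\begin{equation}\label{eq:induction}
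\nu^*\{I_{g_l}\ne I_{h^{e_l}}\}\le2(l-1)\epsilon,\qquad1\le l\le L.
\end{equation}
This is clear for $l=1$. If it holds for $l$, then $\gamma_l$ is
$(2l-1)\epsilon$-transverse for $(I_{g_l},K_{h^{e_{l+1}}})$. By
Lemma~\ref{lemma:compose}, $I_{g_{l+1}}\subset I_{h^{e_{l+1}}}$ outside a
set of measure at most $(2l-1)\epsilon$. The first of these flats has
dimension at least $r$ almost everywhere, and the second has dimension
$r$ outside a set of measure at most $\epsilon$. This proves
\eqref{eq:induction} for $l+1$.

It follows that $\dim I_{g_L}=r<d$ outside a set of measure at most
$(2L-1)\epsilon<1$. On the other hand, $I_\gamma=Z$ almost everywhere for
every $\gamma\in\Gamma$. Thus $g_L\notin\Gamma$, and \eqref{eq:word}
shows that $w(a_1,\dots,a_m)\ne1$. So $w$ is not a law of $\Gamma^*$, and
therefore not a law of $\Gamma$. \qed

\section{Proof of Theorem~\ref{theorem:triangular}}

\subsection{Invariant measures on Grassmannians}
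Let $k$ be a local field, and let $\Gr_j$ be the Grassmannian of
$j$-dimensional subspaces of $k^d$. The group $\Gamma$ acts on
$X\times\Gr_j$ through $\alpha$.

\begin{lemma}\label{lemma:grassmannian}
If $\Gamma$ satisfies a law and $d\ge2$, then for some $0<j<d$ there is
an ergodic invariant probability measure on $X\times\Gr_j$ which projects
to $\nu$.
\end{lemma}

\begin{proof}
It is enough to find a nonzero finite invariant measure whose projection
is absolutely continuous with respect to $\nu$. Indeed, since $\nu$ is
ergodic, almost every ergodic component of such a measure projects to
$\nu$. By Theorem~\ref{theorem:criterion}, there are two cases.

Suppose that $\alpha$ has an invariant system of flats. Since
$k_\omega=k$, the flats are subspaces of $k^d$. By \eqref{eq:lusin},
$\alpha^*(\gamma,y)$ acts on them as $\alpha(\gamma,\pi y)$ does. The
measure $\int\delta_{\pi y}\times\beta_y\,d\nu^*(y)$ is as required.

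Suppose that $\alpha$ is bounded (compare \cite{Schmidt}). Let
$G=PGL_d(k)$, with its Haar measure. There is a compact neighborhood $D$
of the identity such that $\nu\{x\st\alpha(\gamma,x)\in D\}\ge1/2$ for
all $\gamma$. Let $\Gamma$ act on $X\times G$ by
$\gamma(x,g)=(\gamma x,\alpha(\gamma,x)g)$. In $L^2(X\times G)$,
\[
\langle\one_{X\times D^2}\circ\gamma,\ \one_{X\times D}\rangle
\ge\operatorname{vol}(D)/2\quad\text{for all $\gamma\in\Gamma$.}
\]
So the closed convex hull of the orbit of $\one_{X\times D^2}$ does not
contain $0$. Its element $F$ of least norm is invariant, and $|F|^2$ is
the density of a nonzero finite invariant measure on $X\times G$. Push
this measure to $X\times\Gr_1$ by an orbit map $G\to\Gr_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:triangular}]
We use induction on $d$, the case $d=1$ being trivial. For $d\ge2$, pass
to the extension $X\times\Gr_j$ given by Lemma~\ref{lemma:grassmannian}.
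Over this extension, the tautological family of subspaces is invariant.
In a measurable basis adapted to it, $\alpha$ is block upper triangular,
and the two diagonal blocks are cocycles of smaller dimension. Apply the
induction hypothesis to one block, and then, over the resulting
extension, to the other.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:linear}}
(a) Disintegrating over $X$ the invariant flag on $Y$ gives an
equivariant map from $X$ to the probability measures on the full flag
variety. The action of $GL_d(\reals)$ on these measures is smooth and has
amenable stabilizers \cite[\S3.2]{Zimmer}. By the cocycle reduction lemma
\cite[Lemma~5.2.11]{Zimmer}, $\alpha$ is cohomologous to a cocycle with
values in one of these stabilizers.

(b) A compact subgroup of $GL_d(k)$ acts transitively on flags, so we may
take $C$ with values in it. The triangular cocycle is then integrable.
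Its Lyapunov exponents are the numbers
$\sum_\gamma\mu(\gamma)\int c_i(\gamma,y)\,dy$, where $c_i$ is the
logarithm of the absolute value of the $i$-th diagonal entry. They vanish
because $c_i(\gamma^{-1},\gamma y)=-c_i(\gamma,y)$ and $\mu$ is
symmetric.

(c) Let $\Lambda\subset G=GL_d(k)$ be the discrete subgroup. Write the
coupling as $X\times\Lambda$, pass to an ergodic component of $X$, and
apply Theorem~\ref{theorem:triangular} to the resulting cocycle. Since
$G$ is a union of cosets $\Lambda g$, the action of $\Gamma$ on
$Y\times G$ has a fundamental domain. After conjugation by $C$, this
action preserves each set $Y\times Tg$, where $T$ is the upper triangular
group. By Fubini's theorem, the action on $Y\times T$ has a fundamental
domain. Thus $L^2(Y\times T)$, taken with the left Haar measure of $T$,
is a multiple of the regular representation of $\Gamma$. As $T$ is
amenable, there are unit vectors $f_n\in L^2(T)$ which are asymptotically
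invariant under left translations. By dominated convergence, the vectors
$1\otimes f_n$ are asymptotically $\Gamma$-invariant. Hence $\Gamma$ is
amenable. \qed

\section{Proof of Theorem~\ref{theorem:cofinite}}

Let $\alpha:\Gamma\times X\to\Lambda$ be cofinite. We show that if (a) or
(b) fails, then the hypotheses of Theorem~\ref{theorem:criterion} can be
met.

\subsection{Unboundedness}

\begin{lemma}\label{lemma:unbounded}
Let $|\cdot|:\Lambda\to[0,\infty)$ be symmetric, subadditive and
unbounded. Then $\alpha$ is not bounded with respect to $|\cdot|$.
\end{lemma}

\begin{proof}
Suppose that $\nu\{x\st|\alpha(s,x)|>R\}<1/4$ for all $s\in\Gamma$. Along
a common subsequence, for each $\lambda\in\Lambda$ the functions
\[
x\mapsto\sum_s\sigma_N(s)\,\one[\,|\alpha(s,x)\lambda|\le R\,]
\]
converge weakly in $L^2(X)$ to a function $\phi_\lambda$. As in
\eqref{eq:stationary},
\begin{equation}\label{eq:phi}
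\phi_\lambda(x)=\sum_\gamma\mu(\gamma)\,
\phi_{\alpha(\gamma,x)\lambda}(\gamma x).
\end{equation}
As in \S\ref{sec:transverse}, it follows that $\sup_\lambda\phi_\lambda$
is $\Gamma$-invariant. So it is a constant $c$, and
$c\ge\int\phi_1\,d\nu\ge3/4$.

Let $B(x)=\{\lambda\st\phi_\lambda(x)>1/2\}$. If
$|\lambda^{-1}\lambda'|>2R$, then $\phi_\lambda+\phi_{\lambda'}\le1$. So
any $\lambda,\lambda'\in B(x)$ satisfy $|\lambda^{-1}\lambda'|\le2R$. By
\eqref{eq:phi},
\[
\mu(\gamma)\bigl(c-\phi_{\alpha(\gamma,x)\lambda}(\gamma x)\bigr)
\le c-\phi_\lambda(x).
\]
Choosing $\lambda$ with $\phi_\lambda(x)$ close enough to $c$, we see
that $\alpha(\gamma,x)B(x)$ meets $B(\gamma x)$, for every $\gamma$. Thus
a measurable choice of $b(x)\in B(x)$ satisfies
$|b(\gamma x)^{-1}\alpha(\gamma,x)b(x)|\le4R$ for all $\gamma$ and almost
all $x$.

The function
$u(x,\lambda)=\inf_\gamma|b(\gamma x)^{-1}\alpha(\gamma,x)\lambda|$ is
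finite and $\Gamma$-invariant, and
$|b(x)^{-1}\lambda|\le u(x,\lambda)+4R$. Hence
\[
|\lambda'|\le u(x,\lambda)+u(x,\lambda\lambda')+8R
\qquad\text{for all $\lambda'\in\Lambda$.}
\]
Choose $M$ with $\tau\{u\le M\}>1/2$. Since $\tau$ is
$\Lambda$-invariant, this set meets each of its right translates in a
non-null set. So $|\lambda'|\le2M+8R$ for all $\lambda'$, a
contradiction.
\end{proof}

\subsection{Invariant systems}
Let $H$ be as in \S\ref{sec:limits}, and let $\psi:\Lambda\to H$ be a
homomorphism. Then $\Lambda$ acts on flats through $\psi$.

\begin{lemma}\label{lemma:flat}
If $\psi\circ\alpha$ has an invariant system of flats, then there is a
flat $Q$ with $0<\dim Q<d$ such that $f_+^g(Q)f_-^g(Q)=0$ for every
contracting $g\in\psi(\Lambda)$.
\end{lemma}

\begin{proof}
Let $j$ and $\beta_y$ be as in Definition~\ref{def:system}. Let $\cB$ be
the $\sigma$-algebra of all sets of $j$-dimensional flats whose preimage
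under every field is measurable. It is $\Lambda$-invariant, and the
formulas in \S\ref{sec:contracting} show that the functions $f^g_\pm$ are
$\cB$-measurable. For $A\in\cB$, consider the conditional expectation
\[
\Phi_A(x,\lambda)={\mathbb E}\bigl[\,\beta_y(\lambda A)\ \big|\
\pi y=x\,\bigr].
\]
By \eqref{eq:lusin}, $\beta_{\gamma y}$ is the image of $\beta_y$ under
$\alpha(\gamma,\pi y)$. So $\Phi_A$ is a $\Gamma$-invariant function on
$X\times\Lambda$. Also,
$\Phi_{\lambda'A}(x,\lambda)=\Phi_A(x,\lambda\lambda')$. Therefore
\[
m(A)=\int\Phi_A\,d\tau
\]
is a finite $\Lambda$-invariant measure on $\cB$. It is nonzero: if $A$
is the set of all $j$-dimensional flats, then $\Phi_A$ is a positive
constant, by the ergodicity of $\nu$.

Let $g\in\psi(\Lambda)$ be contracting, let $\eta>0$, and put
$A=\{f_+^g\ge\eta,\ f_-^g\ge\eta\}$. By Lemma~\ref{lemma:north:south},
$g^nA\cap A=\emptyset$ for all large $n$. So $A$ has infinitely many
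disjoint translates, and $m(A)=0$. Since $\Lambda$ is countable,
$m$-almost every $Q$ has the stated property.
\end{proof}

\subsection{Proof of (b)}
Suppose that $\Lambda$ has an action of general type, and take
$H=\Lambda$. By Lemma~\ref{lemma:unbounded}, $\alpha$ is not bounded. Let
$g_1,g_2$ be loxodromic elements with no common fixed point on the
boundary. The subsets $\{g_1^+,g_1^-\}$ and $\{g_2^+,g_2^-\}$ of $Z$ are
disjoint. So no point satisfies the conclusion of
Lemma~\ref{lemma:flat}, and $\alpha$ has no invariant system of flats. By
Theorem~\ref{theorem:criterion}, $\Gamma$ satisfies no law. \qed

\subsection{Proof of (a)}
We need the following form of the first step in Tits' argument
\cite{Tits}. We include the proof because $\Lambda$ need not be finitely
generated.

\begin{lemma}\label{lemma:tits}
Suppose that $\Lambda$ has a linear representation with non-amenable
image. Then there are a subgroup $\Lambda_0$ of finite index, a countable
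algebraically closed field $k$ with an absolute value, and an irreducible
representation $\psi:\Lambda_0\to GL_d(k)$ with $d\ge2$, whose image is
Zariski connected and contains a contracting element.
\end{lemma}

\begin{proof}
We may take the field $k$ of the given representation to be countable and
algebraically closed. Pass to the identity component of the Zariski
closure, and divide by its solvable radical. We get a homomorphism from a
finite index subgroup $\Lambda_0$ to a connected semisimple group
$G\subset SL_n(k)$, with Zariski dense non-amenable image.

Some element $g$ of the image has an eigenvalue which is not a root of
unity. Indeed, suppose not, and let $\Delta$ be a finitely generated
subgroup of the image. Its entries generate a finitely generated field,
over which only finitely many roots of unity have degree at most $n$. So
the characteristic polynomial takes finitely many values on $\Delta$, and
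the identity component of the Zariski closure of $\Delta$ is unipotent.
Then every such $\Delta$ is amenable, a contradiction.

By Kronecker's theorem, this eigenvalue has absolute value different from
$1$ for some absolute value on the field which it generates
\cite[Lemma~4.1]{Tits}. Extend that absolute value to the countable field
$k$. As $\det g=1$, the largest absolute value of an eigenvalue of $g$
exceeds $1$. Let $l$ be the number of eigenvalues attaining it, counted
with multiplicity. On $\bigwedge^lk^n$, the element $g$ has a simple
eigenvalue $\theta$ which is strictly largest in absolute value, and
$|\theta|>1$.

Let $\psi$ be the composition factor of the $G$-module $\bigwedge^lk^n$
in which $\theta$ occurs. Its dimension is at least $2$, since $G$ has no
nontrivial characters. The Jordan form shows that $g$ acts in it as a
contracting element.
\end{proof}

Suppose that (a) fails, and take $\Lambda_0$ and $\psi$ from
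Lemma~\ref{lemma:tits}. We may assume that $\Lambda_0=\Lambda$. To see
this, let $\Gamma$ act on $X'=X\times\Lambda/\Lambda_0$ through $\alpha$.
A choice of coset representatives identifies $X\times\Lambda$ with
$X'\times\Lambda_0$ and defines a cocycle $\Gamma\times X'\to\Lambda_0$.
The space $X'$ has finitely many ergodic components. For one of them, say
$X''$, the set $X''\times\Lambda_0$ has positive $\tau$-measure, and the
cocycle over $X''$ is cofinite.

Let $g\in\psi(\Lambda)$ be contracting, with $v$ and $\ell$ as in
\S\ref{sec:contracting}. Since $d\ge2$, we have $|g^m|\to\infty$. By
Lemma~\ref{lemma:unbounded}, $\psi\circ\alpha$ is not bounded.

Suppose that $\psi\circ\alpha$ has an invariant system of flats. Apply
Lemma~\ref{lemma:flat} to the conjugates of $g$. We get a nonzero proper
subspace $Q\subset k_\omega^d$ such that, for every $h\in\psi(\Lambda)$,
\[
hv\in Q\qquad\text{or}\qquad(\ell\circ h^{-1})|_Q=0 .
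\]
The vectors of $k^d$ which lie in $Q$ form a proper subspace of $k^d$,
and the forms in $(k^d)^*$ which vanish on $Q$ form a proper subspace of
$(k^d)^*$. Since $\psi$ and its dual are irreducible, each of the two
conditions defines a proper Zariski closed subset of $\psi(\Lambda)$. But
a Zariski connected group is irreducible as a topological space, so it is
not the union of two such subsets.

Thus $\psi\circ\alpha$ has no invariant system of flats. By
Theorem~\ref{theorem:criterion}, $\Gamma$ satisfies no law. \qed

\end{document}
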